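\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\Wirt}{Wirt}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\cay}{\omega_{\rm Ca}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Flat tori and optimal systolic ratios]{Flat tori, Wirtinger
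constants, and optimal stable systolic ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the optimal stable $4$-systolic ratio of $\HP^2$ and of
$\CP^4$ is $14$, as conjectured by Bangert, Katz, Shnider and
Weinberger, and that no smooth metric attains it. In every dimension,
the common middle-dimensional ratio of $\HP^{2n}$ and $\CP^{4n}$ is the
Wirtinger constant of $\R^{8n}$. Both results come from an exact formula
for the infimal volume of a metric in which given cohomology classes of
degree at least two have comass at most one. The formula reduces the
optimal stable systolic ratio of any closed oriented manifold, in any
degree at least two, to a finite-dimensional problem. The proof
transplants constant forms from flat tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Gromov's inequality and the quaternionic problem}

The first sharp systolic inequalities were those of C.~Loewner for the
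torus and of P.~Pu \cite{Pu} for the real projective plane. We study
their analogues for stable systoles of higher degree. Throughout, $M$ is
a closed connected oriented smooth manifold of dimension $N$, and
metrics are smooth.

Let $L_k$ be the image of $H_k(M;\Z)$ in $H_k(M;\R)$. The stable systole
$\stsys_k(g)$ of a metric $g$ is the least stable norm of a nonzero
element of $L_k$. For $N=kp$, the optimal systolic ratio is
\[
\SR_k(M)=\sup_g\frac{\stsys_k(g)^p}{\vol(g)}.
\]
M.~Gromov \cite[Theorem~4.36]{Gr} deduced from the Wirtinger inequality
that $\SR_2(\CP^m)=m!$, the Fubini--Study metric being extremal.

V.~Bangert, M.~Katz, S.~Shnider and S.~Weinberger \cite{BKSW} discovered
that the quaternionic case behaves differently. They proved that
\[
\SR_{4n}(\HP^{2n})=\SR_{4n}(\CP^{4n}),\qquad 6\le \SR_4(\HP^2)\le 14,
\]
whereas the symmetric metric of $\HP^2$ has ratio $10/3$. They
conjectured that the true value is $14$, and derived this from the
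existence of a compact manifold with $\Spin(7)$ holonomy and $b_4=1$. To
our knowledge no such manifold has been found, and the interval $[6,14]$,
recorded again in \cite{GHK}, has not been narrowed. We prove the
conjecture.

\begin{theorem}\label{t14}
We have $\SR_4(\HP^2)=\SR_4(\CP^4)=14$. On neither manifold is the
supremum attained.
\end{theorem}

Write $|\omega|$ for the Euclidean norm of an exterior form and
$\|\omega\|$ for its comass. Set
\[
\Wirt_{k,p}=\max\bigl\{|\omega^p| : \omega\in\Lambda^k(\R^{kp})^*,\
\|\omega\|\le1\bigr\}.
\]
Then $\Wirt_k=\Wirt_{k,2}$ is the Wirtinger constant of \cite{BKSW},
where it serves as an upper bound for $\SR_k$. This bound is always
sharp.

\begin{theorem}\label{trank}
Let $N=kp$ with $k,p\ge2$, and suppose $b_k(M)=1$. Let $x$ generate the
integral lattice of $H^k(M;\R)$, and suppose that
$D=|\langle x^p,[M]\rangle|$ is nonzero. Then
\[
\SR_k(M)=\Wirt_{k,p}/D.
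\]
In particular, for all $n\ge 1$,
\[
\SR_{4n}(\HP^{2n})=\SR_{4n}(\CP^{4n})=\Wirt_{4n},
\]
and the Cayley plane satisfies $\SR_8(\OP^2)=\Wirt_8$.
\end{theorem}

\begin{corollary}\label{cgrowth}
If $k$ is even, $N=2k$ and $b_k(M)=1$, then
\[
\frac{1}{17k^2\log(4k+1)}\binom{2k}{k}\le\SR_k(M)\le
\frac1{k+1}\binom{2k}{k}.
\]
Hence $\SR_{4n}(\HP^{2n})^{1/n}\to256$ as $n\to\infty$.
\end{corollary}

The upper bound is due to J.~Hebda and M.~Katz \cite{HK}. The previous
lower bound for $\HP^{2n}$ was the Fubini--Study value $\binom{4n}{2n}$,
whose $n$-th root tends to $16$. We do not find the numerical value of
$\Wirt_k$ for even $k\ge6$. That problem of linear algebra remains open,
with a gap of order $k\log k$ between the two bounds.

The systolic ratios of the symmetric metrics were studied by M.~Berger
\cite{Be}. Gromov's inequality turns out to be the only case in which
such a metric is optimal for a stable systole of intermediate degree.

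\begin{corollary}\label{csym}
Let $M$ be $\CP^m$, $\HP^m$ or $\OP^2$, and let $k<N$ be a divisor of
$N$ with $b_k(M)=1$. The symmetric metric realizes $\SR_k(M)$ if and
only if $M=\CP^m$ and $k=2$.
\end{corollary}

For $\HP^m$ and $\OP^2$ this can already be deduced from
\cite{BKSW,Bru}. The case of $\CP^m$ with $k>2$ is new.

We now state the general result. Fix degrees $k_1,\dots,k_r$, and let
$S$ be the free graded-commutative real algebra on generators $u_i$ of
degree $k_i$. Let $S^N$ be its part of degree $N$. For $P\in S^N$ put
\[
\Wirt(P)=\max\bigl\{|P(\varphi_1,\dots,\varphi_r)| :
\varphi_i\in\Lambda^{k_i}(\R^N)^*,\ \|\varphi_i\|\le1\bigr\}.
\]
This is a norm on $S^N$ (Lemma~\ref{lnorm}). For a family
$y=(y_1,\dots,y_r)$ of classes $y_i\in H^{k_i}(M;\R)$, define
\[
V(y)=\max\bigl\{|\langle P(y),[M]\rangle| : P\in S^N,\
\Wirt(P)\le1\bigr\}.
\]
Denote by $\|\;\|_g^*$ the comass norm in cohomology.

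\begin{theorem}\label{tmain}
If $N\ge3$ and $2\le k_i\le N$ for all $i$, then
\[
\inf\bigl\{\vol(g) : \|y_i\|_g^*\le1\text{ for all }i\bigr\}=V(y).
\]
\end{theorem}

Thus pointwise inequalities of Wirtinger type are the only obstruction
to making the volume small. To pass to systoles, call a finite family
$y$ in $H^k(M;\R)$ \emph{admissible} if $\max_i|y_i(h)|\ge1$ for every
nonzero $h\in L_k$.

\begin{theorem}\label{tformula}
Let $N=kp$ with $k,p\ge2$, and let $b=b_k(M)\ge1$. Then
\[
\SR_k(M)=\sup_y\frac1{V(y)},
\]
where $y$ runs over the admissible families with at most $2^b-1$
members, and $1/0=\infty$.
\end{theorem}

Here are some cases with $b>1$ in which the supremum can be evaluated.
Connected sums are taken with all summands oriented alike.

\begin{proposition}\label{pvalues}
For every $b\ge1$,
\[
\SR_2(\#_b\CP^2)=2,\qquad \SR_4(\#_b\HP^2)=14.
\]
Moreover,
\[
\SR_2(S^2\times S^2)=2,\quad \SR_3(S^3\times S^3)=\frac8{\sqrt3},\quad
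\SR_4(S^4\times S^4)=14.
\]
\end{proposition}

The first equality gives a negative answer to the question, raised in
\cite[Section~3]{BKSW}, whether the ratio of $\#_b\CP^2$ tends to zero
with $b$. For $S^2\times S^2$, A.~Kumar \cite{Ku} recently obtained the
upper bound $4$, and suggested that the product of round spheres, of
ratio $1$, should be extremal. The proposition shows that it is not.

Our method belongs to a line of work in which metrics are pulled back
along maps to polyhedra. It starts with I.~Babenko \cite{Ba}, and was
developed for higher systoles by Katz and A.~Suciu \cite{KS} and in
\cite{BKSW}. The closest antecedent is the theorem of M.~Brunnbauer
\cite{Bru} that $\SR_k(M)$ depends only on the multilinear intersection
form in degree $k$. His proof compares two manifolds inside an
Eilenberg--MacLane space, and Section~\ref{sEM} adapts that argument.

The new idea is to compare $M$ with a disjoint union of flat tori, while
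keeping track of a few chosen cohomology classes rather than of the
systole. The torus $T^8$ has $b_4=70$, but it carries a constant Cayley
form, and only the class of this form has to be transplanted to $\HP^2$.
This removes the need for a $\Spin(7)$ manifold with $b_4=1$. Convex
duality then shows that tori suffice for every $M$.

Section~\ref{sW} contains the easy half of Theorem~\ref{tmain}. The tori
are constructed in Section~\ref{stori}, compared with $M$ in
Section~\ref{sEM}, and used to build metrics in Section~\ref{spull}.
Theorems~\ref{trank} and~\ref{tformula} are deduced in
Section~\ref{ssys}. Sections~\ref{scay} and~\ref{sspin} prove
Corollary~\ref{cgrowth} and Theorem~\ref{t14}. The last two sections
prove Corollary~\ref{csym} and Proposition~\ref{pvalues}.

\section{Wirtinger inequalities for polynomials}\label{sW}

The comass of an exterior $k$-form is the largest value it takes on $k$
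unit vectors. The comass norm $\|y\|_g^*$ of a class $y$ is the infimum,
over closed forms representing $y$, of the maximum of the pointwise
comass. By a theorem of H.~Federer \cite{Fe}, see also
\cite[4.35]{Gr}, it is dual to the stable norm in homology. We identify
$N$-forms on $\R^N$ with numbers by means of the standard volume form.

\begin{lemma}\label{lnorm}
The function $\Wirt$ is a norm on $S^N$.
\end{lemma}

\begin{proof}
It is clearly a seminorm. Let $P\neq0$, and let
$u_1^{a_1}\cdots u_r^{a_r}$ be a monomial occurring in $P$. Note that
$a_i\le1$ when $k_i$ is odd. Partition the coordinates of $\R^N$ into
blocks, with $a_i$ blocks of size $k_i$ assigned to the index $i$. Let
$\varphi_i$ be the sum of the volume forms of the blocks assigned to
$i$. The chosen monomial takes the value $\pm\prod a_i!$ on $\varphi$.
Any other monomial of degree $N$ is divisible by some $u_i^{a_i+1}$, and
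$\varphi_i^{a_i+1}=0$. So $P(\varphi)\ne0$, and hence $\Wirt(P)>0$.
\end{proof}

The next lemma is Gromov's argument for $\CP^m$.

\begin{lemma}\label{leasy}
If $\|y_i\|_g^*\le1$ for all $i$, then $\vol(g)\ge V(y)$.
\end{lemma}

\begin{proof}
Let $\lambda>1$, and represent $y_i$ by a closed form $\omega_i$ of
comass at most $\lambda^{k_i}$. For $P\in S^N$ we have
$|P(\omega)|\le\lambda^N\Wirt(P)$ at every point. Integrating gives
$|\langle P(y),[M]\rangle|\le\lambda^N\Wirt(P)\vol(g)$. Now let
$\lambda\to1$.
\end{proof}

\section{Convexity and flat tori}\label{stori}

In this section and the next, the classes $y_i$ are rational, and the
hypotheses of Theorem~\ref{tmain} are in force.

\begin{proposition}\label{ptori}
Let $v>V(y)$ be rational. There is a finite disjoint union $(X,g_X)$ of
oriented flat $N$-tori, of total volume $v$, carrying parallel forms
$\varphi_i$ of degree $k_i$ and comass at most $1$, such that the
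classes $x_i=[\varphi_i]$ are rational and
\begin{equation}\label{ematch}
\langle P(x),[X]\rangle=\langle P(y),[M]\rangle\qquad
\text{for all }P\in S^N.
\end{equation}
\end{proposition}

\begin{proof}
Each tuple $\varphi$ of exterior forms on $\R^N$, of degrees
$k_1,\dots,k_r$, defines a linear functional
$Q_\varphi\colon P\mapsto P(\varphi)$ on $S^N$. Let
$\mathcal C\subset(S^N)^*$ be the convex hull of the $Q_\varphi$ with
all $\|\varphi_i\|\le1$. It is compact. It is symmetric about the
origin, since a reflection of $\R^N$ changes the sign of $Q_\varphi$.
Its support function is $\Wirt$. By Lemma~\ref{lnorm}, $\mathcal C$ is
therefore the unit ball of the norm dual to $\Wirt$.

The functional $Q\colon P\mapsto\langle P(y),[M]\rangle$ has dual norm
$V(y)$, so $Q/v$ is an interior point of $\mathcal C$. Tuples with
rational coefficients are dense among the tuples of comass at most $1$.
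The convex hull of the corresponding functionals is thus a dense convex
subset of $\mathcal C$, and so contains the interior of $\mathcal C$.
Hence
\[
Q=\sum_\alpha t_\alpha Q_{\varphi^\alpha},\qquad
\sum_\alpha t_\alpha=v,\qquad t_\alpha\ge0,
\]
for finitely many rational tuples $\varphi^\alpha$ of comass at most
$1$. Evaluated on monomials, this is a system of linear equations and
inequalities in the $t_\alpha$ with rational coefficients. We may
therefore take the $t_\alpha$ rational, and we discard those that
vanish.

Let $X$ be the disjoint union of the tori
$T_\alpha=\R^N/(t_\alpha\Z\oplus\Z^{N-1})$, where $T_\alpha$ carries the
constant forms $\varphi_i^\alpha$. These forms have rational periods,
and $T_\alpha$ has volume $t_\alpha$. The left side of \eqref{ematch} is
$\sum t_\alpha P(\varphi^\alpha)=Q(P)$.
\end{proof}

\begin{example}
For the generator $y$ of $H^4(\HP^2;\Z)$, a single torus
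$\R^8/(\frac1{14}\Z\oplus\Z^7)$ with the Cayley form satisfies
\eqref{ematch}, because the square of that form is $14$ times the volume
form.
\end{example}

\section{Eilenberg--MacLane spaces and a monotone map}\label{sEM}

Fix $X$ as in Proposition~\ref{ptori}. We first map $M$ and $X$ to a
common manifold in which they become homologous.

\begin{lemma}\label{ltarget}
There exist a simply connected open subset $U$ of a Euclidean space,
classes $c_i\in H^{k_i}(U;\Q)$, a smooth embedding $X\subset U$, and a
continuous map $f\colon M\to U$, such that
\[
c_i|_X=x_i,\qquad f^*c_i=y_i,\qquad f_*[M]=[X]\ \text{ in }H_N(U;\Z).
\]
\end{lemma}

\begin{proof}
Let $K=\prod_iK(\Q,k_i)$. As all $k_i\ge2$, the space $K$ is simply
connected, and we take for it a CW model with one vertex and no
$1$-cells. We use two standard facts \cite[\S\S9,~15]{FHT}. The algebra
$H^*(K;\Q)$ is free graded-commutative on the fundamental classes of the
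factors. The groups $H_j(K;\Z)$, $j>0$, are $\Q$-vector spaces. It
follows that an element of $H_N(K;\Z)$ is determined by its pairings
with polynomials in the fundamental classes.

The families $y$ and $x$ are classified by maps $M\to K$ and $X\to K$.
By \eqref{ematch}, these send $[M]$ and $[X]$ to the same element of
$H_N(K;\Z)$. Singular chains have compact support, so there is a finite
subcomplex $K_0$ which contains the images of both maps and in which the
two classes are already equal. Having no $1$-cells, $K_0$ is simply
connected.

The finite complex $K_0$ is homotopy equivalent to a compact polyhedron,
and hence to an open set $U\subset\R^q$ with $q\ge2N+1$. Transfer the
two maps and the fundamental classes to $U$. By Whitney's theorem, the
map $X\to U$ is homotopic to a smooth embedding.
\end{proof}

We next deform $f$ so that it covers $X$ once and has no volume
elsewhere. The argument is the classical one of H.~Hopf; compare
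\cite[Section~3]{Bru}. Choose a smooth triangulation of $U$ with $X$ as
a subcomplex, and let $Y$ be its $(N-1)$-skeleton.

\begin{proposition}\label{pmono}
The map $f$ is homotopic to a piecewise smooth map $F\colon M\to U$ with
the following property. There are disjoint $N$-simplices
$B_\sigma\subset M$, one for each $N$-simplex $\sigma$ of $X$, such that
$F$ maps $B_\sigma$ diffeomorphically onto $\sigma$ and maps the rest of
$M$ into $Y$.
\end{proposition}

\begin{proof}
Choose the $B_\sigma$ among the simplices of a fine smooth triangulation
of $M$. Since $U$ is connected, homotopy extension allows us to assume
that $f$ maps each $B_\sigma$ onto $\sigma$ by an orientation-preserving
simplicial isomorphism. Let $M_0$ be the complement of the interiors of
the $B_\sigma$. It is a connected manifold with boundary, and
$f(\partial M_0)\subset Y$.

In $H_N(U,Y;\Z)$, the image of $[X]$ is $\sum_\sigma[\sigma]$, and the
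image of $f_*[M]$ is $f_*[M_0,\partial M_0]+\sum_\sigma[\sigma]$.
Lemma~\ref{ltarget} therefore gives
\begin{equation}\label{ezero}
f_*[M_0,\partial M_0]=0\quad\text{in }H_N(U,Y;\Z).
\end{equation}
The pair $(U,Y)$ is $(N-1)$-connected. Since $N\ge3$, the skeleton $Y$
is simply connected. By the relative Hurewicz theorem, the map
$\pi_N(U,Y)\to H_N(U,Y;\Z)$ is an isomorphism.

Merge the $N$-simplices of $M_0$ along a maximal tree of the dual graph.
This gives $M_0$ a CW structure with a single $N$-cell. By cellular
approximation relative to $\partial M_0$, we may assume that $f$ sends
the other cells into $Y$. The $N$-cell then defines an element of
$\pi_N(U,Y)$ whose Hurewicz image is the class \eqref{ezero}. This
element is zero, so the cell can be deformed into $Y$ with its boundary
fixed.

We now have $f(M_0)\subset Y$, and $f$ is still simplicial on
$\partial M_0$. By relative simplicial approximation \cite{Ze}, the map
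$M_0\to Y$ is homotopic, relative to $\partial M_0$, to a map which is
simplicial on a subdivision. Together with the given maps on the
$B_\sigma$, this defines $F$.
\end{proof}

\section{Pullback of metrics and forms}\label{spull}

Let $G$ be a positive semidefinite symmetric $2$-tensor. We say that a
$k$-form $\Omega$ is \emph{bounded by} $G$ if
\[
|\Omega(w_1,\dots,w_k)|\le\prod_{s=1}^kG(w_s,w_s)^{1/2}
\]
for all tangent vectors $w_1,\dots,w_k$ at a common point. For a metric,
this says that the comass is at most $1$. The property is preserved when
$G$ is increased, and when $\Omega$ and $G$ are both pulled back by a
smooth map.

Keep the notation of Section~\ref{sEM}, and let $U_0$ be an open
neighborhood of $F(M)$ with compact closure in $U$.

\begin{lemma}\label{lext}
There are a smooth positive semidefinite tensor $G$ on $U$, restricting
to $g_X$ on $X$, and closed forms $\Omega_i$ representing the $c_i$,
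such that each $\Omega_i$ is bounded by $G$ on $U_0$.
\end{lemma}

\begin{proof}
Let $\pi\colon Z\to X$ be an open tubular neighborhood of $X$ in $U$.
Choose a smooth function $\chi\ge0$ with compact support in $Z$, equal
to $1$ on an open neighborhood $Z'$ of $X$. Let $\Omega_i'$ be any
closed form representing $c_i$. Since $c_i|_X=[\varphi_i]$, we have
$\Omega_i'-\pi^*\varphi_i=d\eta_i$ on $Z$ for some form $\eta_i$. The
form $\Omega_i=\Omega_i'-d(\chi\eta_i)$ represents $c_i$ and equals
$\pi^*\varphi_i$ on $Z'$.

Choose a smooth function $\rho\ge0$ which vanishes on $X$ and equals $1$
outside $Z'$. With $g_E$ the Euclidean metric and $A>0$, put
\[
G=\chi\,\pi^*g_X+A\rho\,g_E .
\]
This tensor restricts to $g_X$ on $X$. On $Z'$ we have $G\ge\pi^*g_X$,
which bounds $\pi^*\varphi_i$. Outside $Z'$ we have $G\ge Ag_E$, which
bounds every $\Omega_i$ on the compact set $\overline{U_0}$ once $A$ is
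large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
By Lemma~\ref{leasy}, we need only construct metrics of volume close to
$V(y)$.

Suppose first that $y$ is rational. Take a rational $v>V(y)$, and let
$X$, $F$, $G$ and $\Omega_i$ be as above. The tensor $F^*G$ is defined
almost everywhere. Outside the $B_\sigma$ it is degenerate, because $F$
has rank less than $N$ there. On $B_\sigma$ it is the pullback of
$g_X|_\sigma$. Hence $\vol(F^*G)=\vol(g_X)=v$, whatever the size of $A$.

The map $F$ is Lipschitz. Mollifying in charts and using a partition of
unity, we obtain smooth maps $F_\nu$ converging uniformly to $F$, whose
differentials are uniformly bounded and converge to $dF$ almost
everywhere. For large $\nu$, the map $F_\nu$ takes values in $U_0$ and
is homotopic to $F$ in $U$. Fix a metric $g_0$ on $M$ and set
\[
g_\nu=F_\nu^*G+\tfrac1\nu\,g_0 .
\]
This is a smooth Riemannian metric. The closed form $F_\nu^*\Omega_i$
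represents $y_i$ and is bounded by $g_\nu$, so
$\|y_i\|^*_{g_\nu}\le1$. By dominated convergence,
$\vol(g_\nu)\to v$. This proves the theorem for rational classes.

Now let $y$ be real, and let $\eps>0$. Let $z=(z_l)$ consist of rational
bases of the groups $H^{k_i}(M;\R)$. The function $V$ is continuous.
Adjoining zero classes to a family does not change $V$, since setting
some of the variables in $P$ equal to zero does not increase $\Wirt(P)$.
So $V(y,\delta z)<V(y)+\eps$ for some rational $\delta>0$. Choose a
rational family $y'$ so close to $y$ that $V(y',\delta z)<V(y)+\eps$ and
\[
y_i-y_i'=\sum_la_{il}\,\delta z_l\qquad\text{with}\qquad
\sum_l|a_{il}|\le\eps .
\]
The rational case gives a metric $g$ of volume less than $V(y)+\eps$ in
which all $y_i'$ and all $\delta z_l$ have norm at most $1$. Then
$\|y_i\|_g^*\le1+\eps$. As $k_i\ge2$, every $y_i$ has norm at most $1$
in the metric $(1+\eps)g$, whose volume is less than
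$(1+\eps)^{N/2}(V(y)+\eps)$. Let $\eps\to0$.
\end{proof}

\section{From comass to stable systoles}\label{ssys}

\begin{proof}[Proof of Theorem~\ref{trank}]
By duality, $\stsys_k(g)=1/\|x\|_g^*$. Scale invariance of the systolic
ratio and Theorem~\ref{tmain} give
\[
1/\SR_k(M)=\inf\{\vol(g):\|x\|_g^*\le1\}=V(x).
\]
The space $S^N$ is spanned by $u_1^p$, so $V(x)=D/\Wirt_{k,p}$. The
integral cohomology ring of each projective space is a truncated
polynomial ring, so for these spaces $D=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tformula}]
If $y$ is admissible and $\|y_i\|_g^*\le1$ for all $i$, then
$\stsys_k(g)\ge1$. Theorem~\ref{tmain} therefore gives
\begin{equation}\label{elower}
\SR_k(M)\ge1/V(y)\qquad\text{for every admissible }y.
\end{equation}

Conversely, let $\stsys_k(g)=1$. By Lemma~\ref{leasy}, it suffices to
find an admissible family of at most $2^b-1$ classes of norm at most
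$1$. Choose finitely many classes of norm $1$ with
$\max_i|y_i(h)|\ge\frac12\|h\|$ for all $h\in H_k(M;\R)$. For each of
the finitely many nonzero $h\in L_k$ with $\|h\|<2$, add a class of norm
$1$ taking the value $\|h\|$ on $h$. The resulting family is admissible.

To bound its size we use Minkowski's parity argument. Take an admissible
family $y_1,\dots,y_r$ of norm at most $1$ with $r$ minimal. It spans
$H^k(M;\R)$, by Minkowski's convex body theorem. For each $i$ in turn,
consider the nonzero $h\in L_k$ with $|y_j(h)|<1$ for all $j\ne i$. Such
$h$ exist by minimality. On this set $|y_i|$ attains a minimum, which is
at least $1$, and we divide $y_i$ by that minimum. The family remains
admissible and its norms do not increase.

At the end there are $h_i\in L_k$ with $y_i(h_i)=1$ and $|y_j(h_i)|<1$
for $j\ne i$. By admissibility, neither $h_i/2$ nor $(h_i+h_j)/2$, for
$i\ne j$, can lie in $L_k$. So the $h_i$ represent distinct nonzero
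elements of $L_k/2L_k$, and $r\le2^b-1$.
\end{proof}

\section{The Cayley form and the size of Wirtinger
constants}\label{scay}

The following inequality is due to Hebda and Katz \cite{HK}. We repeat
the short proof because we need the case of equality.

\begin{lemma}\label{lcat}
Every $k$-form $\omega$ on $\R^{2k}$ satisfies
\[
|\omega^2|\le|\omega|^2\le\frac1{k+1}\binom{2k}k\|\omega\|^2 .
\]
If the second inequality is an equality, then the $1$-form
$\omega(w_1,\dots,w_{k-1},\cdot)$ has length $\|\omega\|$ for all
orthonormal $w_1,\dots,w_{k-1}$.
\end{lemma}

\begin{proof}
The first inequality holds since
$|\omega^2|=|\langle\omega,*\omega\rangle|$. Each of the $1$-forms in
the statement has length at most $\|\omega\|$. Summing their squared
lengths over the $(k-1)$-element subsets of an orthonormal basis gives
$k|\omega|^2\le\binom{2k}{k-1}\|\omega\|^2$, which is the second
inequality. Any orthonormal frame extends to a basis, and the last
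assertion follows.
\end{proof}

Let $\tau$ denote the standard K\"ahler form of $\C^m$. For $m=4$, the
Cayley form
\[
\cay=\tfrac12\tau^2+\re(dz_1\wedge dz_2\wedge dz_3\wedge dz_4)
\]
has comass $1$ \cite{HL}, and its square is $6+8=14$ times the volume
form. With Lemma~\ref{lcat}, this recovers the value $\Wirt_4=14$ of
\cite{BKSW}, see also \cite{DHM}. Theorem~\ref{trank} now yields
\begin{equation}\label{e14}
\SR_4(\HP^2)=\SR_4(\CP^4)=14.
\end{equation}

For large $k$ we use forms with random signs and a standard net
argument. Finer estimates for Gaussian skew-symmetric tensors can be
found in \cite{DR}.

\begin{proof}[Proof of Corollary~\ref{cgrowth}]
Poincar\'e duality gives $D=1$, so $\SR_k(M)=\Wirt_k$ by
Theorem~\ref{trank}. The upper bound is Lemma~\ref{lcat}. For the lower
bound, consider
\[
\omega=\sum_I\eps_I\,(dx_I+*dx_I),
\]
where $I$ runs over the $k$-element subsets of $\{1,\dots,2k\}$
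containing $1$, and the $\eps_I$ are independent uniform signs. Since
$k$ is even, $\omega$ is self-dual, and
$|\omega^2|=|\omega|^2=\binom{2k}k$.

Let $\xi$ be a wedge product of $k$ unit vectors. As $\xi\wedge\xi=0$,
\[
\sum_I(dx_I+*dx_I)(\xi)^2=|\xi|^2+\langle\xi,*\xi\rangle=|\xi|^2\le1 .
\]
By Hoeffding's inequality, $|\omega(\xi)|>t$ has probability at most
$2e^{-t^2/2}$.

The unit sphere of $\R^{2k}$ has a $\frac1{2k}$-net with at most
$(4k+1)^{2k}$ points. Take $t^2=\frac{17}4k^2\log(4k+1)$. The
probability that $|\omega|$ exceeds $t$ on some $k$-tuple of points of
the net is at most
\[
2(4k+1)^{2k^2}e^{-t^2/2}=2(4k+1)^{-k^2/8}\le\tfrac23 .
\]
Fix signs for which this does not happen. Replacing $k$ unit vectors one
at a time by nearest points of the net, we find
$\|\omega\|\le t+\frac12\|\omega\|$. Hence
$\|\omega\|^2\le17k^2\log(4k+1)$, as required.
\end{proof}

\section{$\Spin(7)$ holonomy and the case of equality}\label{sspin}

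We use two known results. First, let $\omega$ be a $4$-form on $\R^8$
such that $\omega(w_1,w_2,w_3,\cdot)$ has length $1$ for every
orthonormal triple. Then $\omega$ defines a triple cross product, and so
an orthogonal transformation carries it to $\cay$ or to $-\cay$
\cite{BG}, \cite[Section~7]{SW}. Second, a closed $4$-form which equals
$\cay$ in some orthonormal frame at each point is parallel
\cite[Proposition~10.5.3]{Jo}.

\begin{proposition}\label{peq}
Let $N=8$ and $b_4(M)=1$. If a metric $g$ satisfies
$\stsys_4(g)^2=14\vol(g)$, then its holonomy is contained in $\Spin(7)$.
\end{proposition}

This is a converse to the computation in \cite[Section~10]{BKSW}.

\begin{proof}
Orient $M$ so that the generator $x$ has square $1$. The class
$a=\stsys_4(g)\,x$ has comass norm $1$, and
$\langle a^2,[M]\rangle=14\vol(g)$. Let $\theta$ be its harmonic
representative, and let $\omega_\nu$ be representatives of comass at
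most $1+1/\nu$. Since $\omega_\nu-\theta$ is exact, it is orthogonal to
$\theta$. By Lemma~\ref{lcat},
\[
\begin{aligned}
14\vol(g)=\int\theta\wedge\theta\le\int|\theta|^2
&=\int|\omega_\nu|^2-\int|\omega_\nu-\theta|^2\\
&\le14\bigl(1+\tfrac1\nu\bigr)^2\vol(g)-\int|\omega_\nu-\theta|^2 .
\end{aligned}
\]
Thus $\omega_\nu\to\theta$ in $L^2$, and $\int|\theta|^2=14\vol(g)$. A
subsequence converges almost everywhere, so the smooth form $\theta$ has
comass at most $1$. Then $|\theta|^2\le14$ pointwise, and equality must
hold at every point.

By Lemma~\ref{lcat} and the first result quoted above, $\theta$ is
orthogonally equivalent to $\pm\cay$ at each point. The orbits of
$\pm\cay$ are compact and $M$ is connected, so one sign works
everywhere. By the second result, $\theta$ is parallel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t14}]
By \eqref{e14} and Proposition~\ref{peq}, it remains to exclude metrics
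with holonomy contained in $\Spin(7)$. Such a metric is Ricci-flat, and
the manifold is spin and has a nonzero parallel half-spinor $s$
\cite{Jo}. This rules out $\CP^4$, which is not spin.

On $\HP^2$ the Dirac operator has index zero by the Lichnerowicz
theorem, since the symmetric metric has positive scalar curvature. So
there is a nonzero harmonic spinor $s'$ of chirality opposite to that of
$s$. As the scalar curvature vanishes, $s'$ is parallel. At each point,
Clifford multiplication $w\mapsto w\cdot s$ is an isomorphism between
two real vector spaces of dimension $8$. Hence
$w\mapsto\langle w\cdot s,s'\rangle$ is a nonzero parallel $1$-form.
This contradicts $b_1(\HP^2)=0$.
\end{proof}

\section{Symmetric metrics of projective spaces}

By the Wirtinger inequality, the form $\kappa=\tau^j/j!$ on $\C^{jp}$
has comass $1$. It shows that $\Wirt_{2j,p}\ge(jp)!/(j!)^p$.

\begin{lemma}\label{lpert}
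If $j,p\ge2$, then $\Wirt_{2j,p}>(jp)!/(j!)^p$.
\end{lemma}

\begin{proof}
Put $m=jp\ge4$ and $\Theta=dz_1\wedge\dots\wedge dz_4$. The $2j$-form
$\beta=\re\Theta\wedge\tau^{j-2}$ has components of types $(j+2,j-2)$
and $(j-2,j+2)$ only. We claim that $\|\kappa+t\beta\|\le1$ for small
$t$.

Let $\xi$ be a unit simple $2j$-vector. Putting the restriction of
$\tau$ to its plane in normal form, we write
$\xi=\pm\bigwedge_{s=1}^j(a_s\wedge b_s)$, where the $2j$ vectors are
orthonormal and
\[
|\kappa(\xi)|=\lambda_1\cdots\lambda_j,\qquad
\lambda_s=\tau(a_s,b_s)\in[0,1].
\]
Then $b_s=\lambda_s\,ia_s+w_s$ with $|w_s|^2=1-\lambda_s^2$. Let
$\mu=\max_s|w_s|$, so that
$|\kappa(\xi)|\le\sqrt{1-\mu^2}\le1-\mu^2/2$.

Expand $\xi$ into $2^j$ terms using this decomposition of the $b_s$.
Each $a_s\wedge ia_s$ has type $(1,1)$. A term containing at most one
$w_s$ thus has components of types $(j,j)$ and $(j\pm1,j\mp1)$ only, and
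$\beta$ vanishes on it. Therefore $|\beta(\xi)|\le2^j\|\beta\|\mu^2$.
This proves the claim for $|t|\le(2^{j+1}\|\beta\|)^{-1}$.

Next, $\kappa^{p-1}\wedge\beta=0$ for reasons of type, whereas
\[
\kappa^{p-2}\wedge\beta^2=\frac{(\re\Theta)^2\wedge\tau^{m-4}}
{(j!)^{p-2}}=\frac{8\,(m-4)!}{(j!)^{p-2}}>0 .
\]
So $(\kappa+t\beta)^p=\kappa^p+ct^2+O(t^3)$ with $c>0$, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{csym}]
The lattice $L_k$ is generated by a projective subspace of some
dimension $j$ over $\C$, $\mathbb H$ or $\mathbb O$, and the volume of
this subspace bounds $\stsys_k$ from above. With sectional curvature in
$[1,4]$, the volumes of $\CP^j$, $\HP^j$ and $\OP^j$ are \cite{Be}
\[
\frac{\pi^j}{j!},\qquad\frac{\pi^{2j}}{(2j+1)!},\qquad
\frac{6\pi^{4j}}{(4j+3)!}.
\]
Put $p=N/k\ge2$. The ratios of the symmetric metrics are then at most
\[
\frac{(jp)!}{(j!)^p},\qquad\frac{(2jp+1)!}{((2j+1)!)^p},\qquad
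\frac{66}7,
\]
respectively. The second is less than $(2jp)!/((2j)!)^p$, because
$2jp+1<(2j+1)^p$. The third is less than $8!/(4!)^2=70$. In both cases
the ratio is less than $\Wirt_{k,p}$, which is $\SR_k(M)$ by
Theorem~\ref{trank}. For $\CP^m$ with $j\ge2$, the same conclusion
follows from Lemma~\ref{lpert}. The case of $\CP^m$ with $j=1$ is
Gromov's theorem.
\end{proof}

\section{Connected sums and products of spheres}

Let $C_k$ be the maximum of $|\omega|^2/\|\omega\|^2$ over nonzero
$k$-forms on $\R^{2k}$. By \cite{HK}, we have $C_2=2$, $C_3=4$ and
$C_4=14$. The upper bounds in Proposition~\ref{pvalues} follow from the
$L^2$ argument of Hebda \cite{He}, which is also used in
\cite[Section~3]{BKSW}.

\begin{proof}[Proof of Proposition~\ref{pvalues}]
\emph{Upper bounds.} Give $H^k(M^{2k};\R)$ the $L^2$ norm $|\;|_2$ of
harmonic forms. Let $e$ be a nonzero integral class. The stable norm of
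its Poincar\'e dual is the supremum of $\int e\wedge\omega$ over closed
forms $\omega$ of comass at most $1$. By Cauchy--Schwarz,
\[
\stsys_k(g)^2\le C_k\,|e|_2^2\,\vol(g).
\]

On the connected sums, all harmonic $k$-forms are self-dual, so a
standard generator has $|e|_2=1$.

On $S^k\times S^k$ with $k$ even, let $e,e'$ be the standard generators.
They span the two isotropic lines of the intersection form. The Hodge
star interchanges these lines, so $*e$ is a multiple of $e'$. Hence
$|e|_2|e'|_2=|\int e\wedge e'|=1$, and one of the two has norm at most
$1$.

On $S^3\times S^3$, the Hodge star is an orthogonal complex structure on
$H^3$, so the intersection form is the area form of $|\;|_2$. The
integral lattice thus has covolume $1$. As the Hermite constant of the
plane is $2/\sqrt3$, it contains $e\ne0$ with $|e|_2^2\le2/\sqrt3$. This
gives all five upper bounds.

\emph{Lower bounds.} We apply \eqref{elower}. For $k=2$ or $4$, let
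$\varphi$ be the K\"ahler form of $\C^2$ or the Cayley form. It has
comass $1$ and square $C_k$.

On a connected sum, the standard basis $y_1,\dots,y_b$ is admissible.
For $P=\sum a_{ij}u_iu_j$ we have
$\langle P(y),[M]\rangle=\sum a_{ii}$. The average of
$P(\pm\varphi,\dots,\pm\varphi)$ over all choices of signs is
$C_k\sum a_{ii}$. Hence $V(y)\le1/C_k$.

On $S^k\times S^k$ with $k=2$ or $4$, the family $y=(e,e')$ is
admissible. For $P=a_{11}u_1^2+a_{12}u_1u_2+a_{22}u_2^2$ we have
$\langle P(y),[M]\rangle=a_{12}$, and
$P(\varphi,\varphi)-P(\varphi,-\varphi)=2C_ka_{12}$. Again
$V(y)\le1/C_k$.

On $S^3\times S^3$, identify $H_3(M;\R)$ with $\C$ so that
$L_3=\Z[\zeta]$, where $\zeta=e^{i\pi/3}$. Put $y_j(h)=\re(\zeta^jh)$
for $j=0,1,2$. Then $\max_j|y_j(h)|$ equals $1$ on the six units. It is
at least $\frac{\sqrt3}2|h|\ge\frac32$ on the other nonzero lattice
points. So $y$ is admissible.

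On $\C^3$, let $\Theta=dz_1\wedge dz_2\wedge dz_3$ and
$\varphi_j=\re(\zeta^j\Theta)$. These forms have comass at most $1$ by
Hadamard's inequality. The $\varphi_j$ are the same linear combinations
of $\re\Theta$ and $\im\Theta$ as the $y_j$ are of the classes
$\re h$ and $\im h$. The product of these two classes is
$\pm\sqrt3/2$, the covolume of $\Z[\zeta]$, while
$|\re\Theta\wedge\im\Theta|=4$. All products of a class or form of
degree $3$ with itself vanish. Hence
\[
|P(\varphi)|=\frac8{\sqrt3}\,|\langle P(y),[M]\rangle|
\qquad\text{for all }P\in S^6,
\]
where $S^6$ is the degree $6$ part of the algebra $S$. Therefore
$V(y)\le\sqrt3/8$, which completes the proof.
\end{proof}

\end{document}
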